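\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ME}{\cong_{ME}}
\newcommand{\Rig}{{\bf Rig}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\title[ME-rigidity for wreath products with arbitrary lamps]{Some ME-rigidity results for wreath product groups with arbitrary lamps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study measure equivalence (ME) between wreath products $H\wr\G$ and $K\wr\La$ of non-trivial groups by infinite groups. We show that it forces $\G$ to be ME to $\La$, and $H^{(\G)}$ to be ME to $K^{(\La)}$, as soon as $K$ is non-amenable, or $\La$ has property (T), or $\La$ is a non-amenable product of infinite groups. Nothing is required of the other three groups. We also exhibit a right-angled Artin group $\G$ for which the ME class of $H\wr\G$, with $H$ finite, determines the order of $H$. In particular $C_2\wr\G$ and $C_3\wr\G$ are not ME, which answers a question of Tucker-Drob and Wr\'obel.
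\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and Notations}

This paper is about recovering the ingredients of a wreath product group from the orbit structure of its probability measure preserving actions.

Two countable groups $G$, $G'$ are \emph{measure equivalent}, written $G\ME G'$, if they admit a \emph{coupling}. This is a non-zero standard measure space with commuting measure preserving actions of $G$ and $G'$, each having a fundamental domain of finite measure. Equivalently, the groups have stably orbit equivalent free ergodic actions. All infinite amenable groups are measure equivalent \cite{OW}, so algebraic structure can be recovered only in the presence of non-amenability.

By a \emph{wreath product} we will always mean a group $H\wr_I\G=H^{(I)}\rtimes\G$, where $H$ is countable and non-trivial, $\G$ is countably infinite, $I$ is a non-empty countable $\G$-set with finite stabilizers, and $H^{(I)}=\bigoplus_{i\in I}H_i$ is a direct sum of copies of $H$. We call $H$ the lamp group, and we write $H\wr\G$ when $I=\G$.

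The first results deducing $\G\ME\La$ from $H\wr\G\ME K\wr\La$ concerned amenable lamps. For torsion-free non-elementary hyperbolic $\G,\La$, and more generally for torsion-free groups in their class $\mathcal C$, this follows from the work of Monod and Shalom on amenable radicals \cite{MS}. Sako \cite{Sa} treated non-amenable products of infinite exact groups. Using deformation/rigidity theory, Chifan, Popa and Sizemore \cite[Theorem 0.1]{CPS} then proved that $H\wr_I\G\ME K\wr_J\La$ implies $\G\ME\La$ when $\G,\La$ are icc and \emph{both} wreath products fall under the same one of the following cases:
\begin{enumerate}
\item the acting group has property (T) and the lamp group has the Haagerup property;
\item both groups have property (T) and the lamp group is icc;
\item the acting group is a non-amenable product of infinite groups and the lamp group is amenable.
\end{enumerate}
In case (2) they also obtained $H^{(I)}\ME K^{(J)}$. They asked which lamp groups can be allowed, even over acting groups with property (T), and when the direct sums are remembered. More recently, Ding and Drimbe \cite[Corollary F]{DD} obtained $\G\ME\La$ and $H\ME K$ for non-amenable bi-exact lamps and non-amenable hyperbolic acting groups. They credit Ioana and Tucker-Drob with the case where all four groups are icc hyperbolic.

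In the opposite direction, Tucker-Drob and Wr\'obel \cite{TW} discovered that the groups $H\wr\mathbb F_2$, with $H$ non-trivial and amenable, are all measure equivalent. For some other acting groups they recovered the order of $H$ from particular actions. They left open whether there is any group $\G$ with $C_2\wr\G\not\ME C_3\wr\G$.

To state our first result, denote by $\Rig$ the class of countable groups $\La$ having an infinite subgroup $\La_0$ such that:
\begin{enumerate}
\item[(a)] either $\La_0$ has relative property (T) in $\La$, or its centralizer in $\La$ is non-amenable;
\item[(b)] $\La_0$ lies in no proper almost malnormal subgroup of $\La$.
\end{enumerate}
Here $\La_1\le\La$ is almost malnormal if $\La_1\cap\la\La_1\la^{-1}$ is finite for all $\la\notin\La_1$, so (b) holds whenever $\La_0$ is normal. These conditions come from Popa's cocycle superrigidity theorems \cite{P2,P3}. The class contains the infinite property (T) groups, the non-amenable products of two infinite groups, $\mathbb Z^2\rtimes SL_2(\mathbb Z)$, and the non-abelian right-angled Artin groups with connected graph.

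\begin{thm}\label{A}
Assume that $H\wr_I\G\ME K\wr_J\La$. Then $H$ is amenable if and only if $K$ is amenable. If $K$ is non-amenable, or if $\La\in\Rig$, then
$$\G\ME\La\qquad\text{and}\qquad H^{(I)}\ME K^{(J)}.$$
\end{thm}

Thus for non-amenable lamps the acting group is always remembered, and over property (T) groups every lamp group is allowed. Moreover, the hypotheses concern only one of the two wreath products. Theorem \ref{A} contains cases (1)--(3) above, and it removes the hyperbolicity assumption from the result of Ding and Drimbe (Corollary \ref{biexact}).

Our second result answers the question from \cite{TW}.

\begin{thm}\label{B}
Let $\G=\langle a_0,a_1,a_2,a_3\mid [a_0,a_1]=[a_1,a_2]=[a_2,a_3]=e\rangle$. Let $H$ be a non-trivial finite group and $K$ a non-trivial countable group. Then $H\wr\G\ME K\wr\G$ if and only if $|H|=|K|$.
\end{thm}

The proofs work directly with the cocycle of a coupling. For non-amenable lamps, we combine a function of Ozawa with a truncation of lamp configurations. This locates every subgroup with non-amenable centralizer, whatever $H$ and $\G$ are. For amenable lamps we first place $\La$ inside $\G$, following the strategy of \cite{Sa,CPS}. The commutation of distant lamps then replaces the hypothesis on $\G$ used in those papers.

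For Theorem \ref{B} we view the two kinds of lamps as two coordinate systems on the same orbits. We count the points which are close to each other in both systems, and obtain an invariant submodular function. Bowen's $f$-invariant technique \cite{Bo} applies to this function because $\G$ is free-by-cyclic. No change of scale can interfere, because all self-couplings of $\G$ have index one.

\vskip 0.1in
\noindent{\bf Organization of the paper.} Section 1 constructs three maps on wreath products, and Section 2 sets up intertwining for couplings. Sections 3 and 4 locate commuting and rigid subgroups, and Section 5 deduces Theorem \ref{A}. The last two sections prove Theorem \ref{B}.

\vskip 0.1in
\noindent{\bf Notations.} All maps are measurable and null sets are ignored. For a countable set $\mathcal Y$, we write $\Fin(\mathcal Y)$ for its non-empty finite subsets and $\Prob(\mathcal Y)\subset\ell^1(\mathcal Y)$ for its probability measures. A family of $\mathcal Y$-valued random variables is \emph{tight} if for each $\e>0$ there is one finite set in which each of them lies with probability at least $1-\e$. A sequence of them \emph{tends to infinity} if the probability of lying in any given finite set tends to $0$.

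Let $(\Omega,m)$ be a coupling of $G$ and $G'$. After taking its product with a free probability measure preserving action, we may and do assume that $G\times G'$ acts freely. We write $\vol(Y/B)$ for the measure of a fundamental domain of a group $B$ acting on $Y$. If $Y$ is partitioned into sets permuted transitively by $B$, and one of them, $Y_0$, has stabilizer $B_0$, then
\begin{equation}\label{induce}
\vol(Y/B)=\vol(Y_0/B_0).
\end{equation}

Choose a $G$-fundamental domain $X$, with normalized measure $\mu$. The cocycle $c:G'\times X\to G$ and the $\mu$-preserving action $G'\curvearrowright X$ are defined by $q\cdot x=c(q,x)qx\in X$. Let $Q\le G'$ and let $X_0\subset X$ be $Q$-invariant. A map $\varphi$ from $X_0$ to a $G$-set is \emph{$Q$-equivariant} if $\varphi(q\cdot x)=c(q,x)\varphi(x)$ for $q\in Q$. We identify such a map with its $G$-equivariant, $Q$-invariant extension to $GX_0\subset\Omega$.

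If $G$ acts unitarily on $\mathcal K$, then $Q$ acts unitarily on $L^2(X_0;\mathcal K)$ by $(q\xi)(q\cdot x)=c(q,x)\xi(x)$. The representation $L^2(X;\ell^2G)\cong L^2(\Omega)$ is a multiple of the regular representation of $G'$. Its coefficients vanish at infinity, so
\begin{equation}\label{proper}
q_n\to\infty\text{ in }G'\quad\Longrightarrow\quad c(q_n,\cdot)\text{ tends to infinity}.
\end{equation}

\section{Three maps on wreath product groups}

Let $G=H\wr_I\G$ and $N=H^{(I)}$. Write $g\in G$ as $g=f_g\bar g$, with $f_g\in N$ and $\bar g\in\G$, and let $G$ act on $I$ through $\G$. Put $L(g)=\supp f_g$ and $R(g)=L(g^{-1})=g^{-1}L(g)$. Then $R(g)$ is empty exactly when $g\in\G$, and
\begin{equation}\label{supp}
R(gh)\subset R(h)\cup h^{-1}R(g),\qquad R(\g g\g')=\g'^{-1}R(g)\quad(\g,\g'\in\G).
\end{equation}
We will often use that, for a finite set $S\subset I$, only finitely many $\g\in\G$ satisfy $\g S\cap S\neq\emptyset$.

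The first map is due to Ozawa (\cite{Oz}, \cite[Section 15.3]{BO}). We give the proof to make clear that it requires nothing of $H$ and $\G$.

\begin{lem}\label{ozawa}
There is $\zeta:G\to\Prob(\G)$ with the following property. For all $s,t\in G$ and $\e>0$ there is a finite $F\subset G$ such that $\|\zeta(sgt)-\bar s\zeta(g)\|_1<\e$ for $g\notin F\G F$.
\end{lem}

\begin{proof}
Fix proper length functions on $H$ and $\G$, and representatives $i_1,i_2,\dots$ of the orbits in $I$. The function $|i|=\min\{n+|\g|:\g i_n=i\}$ is proper on $I$, and $\big||\g i|-|i|\big|\le|\g|$. Let $n(g)=1+|L(g)|$, and define $\xi_g\in\ell^1(I)$, supported on $L(g)$, by
$$\xi_g(i)=\min(|i|,|g^{-1}i|)+|f_g(i)|\qquad(i\in L(g)).$$
The norms $\|\xi_{sg}-s\xi_g\|_1$ and $\|\xi_{gs}-\xi_g\|_1$ are at most $|s|\,n(g)$ for $s\in\G$, and at most $|j|+|s|$ for $s\in H_j$. These multiplications change $n(g)$ by at most one. Hence for all $s,t\in G$ there is $C_{s,t}$ with $\|\xi_{sgt}-s\xi_g\|_1\le C_{s,t}\,n(g)$.

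Suppose $g\notin\G$ and $\|\xi_g\|_1\le Cn(g)$. Then $\xi_g\le4C$ on at least half of $L(g)$, and this half lies in $U\cup gU$, where $U=\{i:|i|\le4C\}$. Thus $|L(g)|\le4|U|$ and $\|\xi_g\|_1\le C':=8C|U|$. So $f_g$ has values of length at most $C'$ and is supported in $U'\cup gU'$, where $U'=\{i:|i|\le C'\}$. Therefore $g=f_1\bar gf_2$, with $f_1,f_2$ in a finite subset of $N$ depending only on $C$.

It follows that $g\mapsto\xi_g/\|\xi_g\|_1$, defined arbitrarily on $\G$, has the required property with values in $\Prob(I)$. Compose it with the equivariant affine map $\Prob(I)\to\Prob(\G)$ that sends $\delta_i$, for $i\in\G i_n$, to the uniform measure on $\{\g:\g i_n=i\}$.
\end{proof}

The second map erases the lamps outside a moving window. For a finite set $W\subset I$, define $\kappa_W:G\times\G\to G$ by $\kappa_W(g,\g)=(f_g|_{\g W})\,\g$.

\begin{lem}\label{window}
If $R(s)\subset\g W$ and $gL(t)\cap\g W=\emptyset$, then $\kappa_W(sgt,\bar s\g)=s\,\kappa_W(g,\g)$.
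\end{lem}

\begin{proof}
By the second assumption, $f_{gt}$ and $f_g$ agree on $\g W$. By the first, $f_s$ is supported in $\bar s\g W$. Since $f_{sgt}=f_s\bar sf_{gt}\bar s^{-1}$, its restriction to $\bar s\g W$ is $f_s\bar s(f_g|_{\g W})\bar s^{-1}$. Multiply on the right by $\bar s\g$.
\end{proof}

The third map plays the role of the malleable deformations in \cite{Io,CPS}.

\begin{lem}\label{affine}
If $H$ is amenable, then $G$ has an affine isometric action on a Hilbert space, with a point $o$ whose stabilizer is $\G$, and there is a $G$-equivariant map from the non-empty bounded subsets of $Go$ to $\Fin(G/\G)$.
\end{lem}

\begin{proof}
By \cite{BCV}, $H$ has a proper affine isometric action on a Hilbert space $\mathcal H_0$. Adding a copy of $\ell^2H$ and moving the origin, we can arrange that $\|h0\|\ge1$ for $h\ne e$. Let $G$ act on $\bigoplus_I\mathcal H_0$, with $N$ acting coordinatewise and $\G$ permuting the summands, and let $o=0$. To a bounded set associate its circumcenter $\xi$, and then the set of points of $Go$ nearest to $\xi$. This set is the product over $i\in I$ of the sets of points of $H0$ nearest to $\xi_i$. The factors are finite and non-empty, and they equal $\{0\}$ when $\|\xi_i\|<1/2$. So the product is finite and non-empty.
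\end{proof}

\section{Intertwining in couplings}

In this section $\Omega$ is a coupling of two countable groups $G,G'$. We use the measure equivalence form of Popa's intertwining technique \cite{P1}, introduced by Sako \cite{Sa}.

For $Q\le G'$ and $B\le G$, let $X(Q,B)$ be the largest $Q$-invariant subset of $X$ carrying a $Q$-equivariant map to $\Fin(G/B)$. It exists by exhaustion. We write $Q\prec^sB$ if $X(Q,B)=X$, and use the same symbol with the roles of $G$ and $G'$ exchanged. If $\varphi$ is $Q$-equivariant and $h\in G'$, then $(h\varphi)(h\cdot x)=c(h,x)\varphi(x)$ defines an $hQh^{-1}$-equivariant map. Hence $X(Q,B)$ is invariant under the normalizer of $Q$.

\begin{lem}\label{criterion}
Let $X_0\subset X$ be non-null and $Q$-invariant.
\begin{enumerate}
\item If $X_0\cap X(Q,B)$ is null, there are $q_n\in Q$ with $\mu\{x\in X_0:c(q_n,x)\in FBF\}\to0$ for every finite $F\subset G$.
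\item Let $G$ act by affine isometries on a Hilbert space containing a point $o$. Either a non-null invariant subset of $X_0$ carries a $Q$-equivariant map to the non-empty bounded subsets of $Go$, or there are $q_n\in Q$ with $\|c(q_n,x)o-o\|\to\infty$ in measure on $X_0$.
\item If $B$ is normal, then $Q\prec^sB$ if and only if the $G/B$-valued family $(c(q,\cdot)B)_{q\in Q}$ is tight.
\item If $Q$ is infinite, there is no $Q$-equivariant map from $X_0$ to a countable $G$-set with finite stabilizers.
\end{enumerate}
\end{lem}

\begin{proof}
In a unitary representation of $Q$ without non-zero invariant vectors, the closed convex hull of every orbit contains $0$. So $\inf_q\operatorname{Re}\langle q\xi,\xi\rangle\le0$ for every $\xi$.

(1) There is no non-zero invariant $\eta\in L^2(X_0;\ell^2(G/B))$, since the set where $|\eta(x)|$ is maximal would define an equivariant map on $\{\eta\ne0\}$. For symmetric $F$ and the constant function $\xi=1_{FB/B}$, we have $\langle q\xi,\xi\rangle\ge\mu\{x\in X_0:c(q,x)\in FBF\}$. Now let $F$ exhaust $G$.

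(2) By Schoenberg's theorem there is a unitary representation $\mathcal K$ of $G$, spanned by an equivariant family $(e_v)_{v\in Go}$ with $\langle e_v,e_w\rangle=\exp(-\|v-w\|^2)$. Note that $e_v\to0$ weakly as $\|v-o\|\to\infty$. If $\eta\in L^2(X_0;\mathcal K)$ is invariant and non-zero, then on $\{\eta\ne0\}$ the sets
$$\Big\{v:|\langle\eta(x),e_v\rangle|\ge\tfrac12\sup_w|\langle\eta(x),e_w\rangle|\Big\}$$
give the first alternative. If there is no such $\eta$, the constant function $\xi=e_o$ gives the second.

(3) If $\varphi:X\to\Fin(G/B)$ is equivariant, then $c(q,x)B\in\varphi(q\cdot x)\varphi(x)^{-1}$, which gives tightness. The converse follows from (1), applied to $X\setminus X(Q,B)$.

(4) On a non-null invariant set, such a map $\varphi$ takes values in one orbit $Gy$. The indicator functions of $\{g:gy=\varphi(x)\}$ then form a non-zero $Q$-invariant vector in $L^2(X;\ell^2G)$, which is impossible.
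\end{proof}

Let $P\le G'$, let $X_0$ be non-null and $P$-invariant, and let $\mathcal Y$ be a countable $G$-set. We say that $P$ is \emph{$\mathcal Y$-amenable on $X_0$} if there are maps $\eta_n:X_0\to\Prob(\mathcal Y)$ with
$$\int_{X_0}\|\eta_n(p\cdot x)-c(p,x)\eta_n(x)\|_1\,d\mu(x)\to0\qquad\text{for all }p\in P.$$

\begin{lem}\label{amenable}
\begin{enumerate}
\item Suppose that $Q$ commutes with $P$ and preserves $X_0$. Let $q_n\in Q$, $g_n(x)=c(q_n,x)^{-1}$ and $\zeta:G\to\Prob(\mathcal Y)$. If $\|\zeta(sg_nt)-s\zeta(g_n)\|_1\to0$ in measure on $X_0$ for all $s,t\in G$, then $P$ is $\mathcal Y$-amenable on $X_0$.
\item If $B\le G$ is amenable and $P$ is $G/B$-amenable on $X_0$, then $P$ is amenable. In particular, $P$ is amenable if $X(P,B)$ is non-null.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The cocycle identity for $pq_n=q_np$ reads
\begin{equation}\label{comm}
g_n(p\cdot x)=c(p,x)\,g_n(x)\,c(p,q_n\cdot x)^{-1}.
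\end{equation}
The two outer factors have distributions independent of $n$, so they are tight. Hence $\eta_n=\zeta\circ g_n$ works.

(2) Choose a section $\sigma:G/B\to G$. For $\eta:X_0\to\Prob(G/B)$ and $\nu\in\Prob(B)$, put $\Theta(x)=\sum_y\eta(x)(y)\,\sigma(y)\nu\in\Prob(G)$. With $s=c(p,x)$ we have
$$\|\Theta(p\cdot x)-s\Theta(x)\|_1\le\|\eta(p\cdot x)-s\eta(x)\|_1+\sum_y\eta(x)(y)\,\|\nu-\sigma(sy)^{-1}s\sigma(y)\nu\|_1.$$
For fixed $\eta$, the integral of the last sum tends to $0$ as $\nu$ runs through an asymptotically invariant sequence. So $P$ is $G$-amenable on $X_0$. The functions $\Theta^{1/2}$ are then almost invariant vectors in a multiple of the regular representation of $P$.
\end{proof}

The next lemma is the counterpart of the control of normalizers in \cite[Theorem 3.1]{P1}.

\begin{lem}\label{malnormal}
Let $G=H\wr_I\G$ and let $Q\le G'$ be infinite.
\begin{enumerate}
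\item Every $Q$-invariant subset of $X(Q,\G)$ carries a unique $Q$-equivariant map to $\Fin(G/\G)$, and its values are singletons. We denote the map on $X(Q,\G)$ by $\varphi_Q$.
\item If $Q$ is normal in $Q_1\le G'$, then $X(Q,\G)=X(Q_1,\G)$.
\item If $Q\prec^s\G$, then $\{h\in G':h\varphi_Q=\varphi_Q\}$ is an almost malnormal subgroup of $G'$ containing $Q$.
\item $X(G',\G)$ is null.
\end{enumerate}
\end{lem}

\begin{proof}
For $e\neq f\in N$, the group $\G\cap f\G f^{-1}$ preserves $\supp f$, so it is finite. Thus finite subsets of $G/\G$ with at least two points have finite stabilizers. The union of two equivariant maps is equivariant, so (1) follows from Lemma \ref{criterion}(4).

For (2), uniqueness gives $h\varphi_Q=\varphi_Q$ for all $h\in Q_1$. For (3), call the subgroup $Q_1$. Both $\varphi_Q$ and $h\varphi_Q$ are equivariant for $Q_1\cap hQ_1h^{-1}$, so they coincide if this group is infinite.

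For (4), the fibers of $\varphi_{G'}$ in $\Omega$ are infinitely many disjoint $G'$-invariant sets, permuted transitively by $G$. Their $G'$-covolumes are equal and have finite sum, so they vanish.
\end{proof}

\begin{lem}\label{quotient}
Let $G=N\rtimes\G$ and $G'=N'\rtimes\La$ be any semidirect products. Assume $N'\prec^sN$ and $N\prec^sN'$. Then $N\ME N'$, and $\Omega$ is a countable disjoint union of $G\times G'$-invariant sets $\Omega_n$ such that each $\Omega_n/N$ is a coupling of $\G$ and $\La$.
\end{lem}

\begin{proof}
On the $\sigma$-algebra $\mathcal B$ of $N\times N'$-invariant sets, consider the measures $\nu(E)=\vol(E/N)$ and $\nu'(E)=\vol(E/N')$. They are $\G\times\La$-invariant and have the same null sets.

The assumptions give $\mathcal B$-measurable maps $\sigma:\Omega\to\Fin(\G)$ and $\sigma':\Omega\to\Fin(\La)$, equivariant for $\G$ and $\La$ respectively. Put $w=1_{\{e\in\sigma\}}/|\sigma|$ and $w'=1_{\{e\in\sigma'\}}/|\sigma'|$. Then $\sum_\g w(\g\om)=\sum_\la w'(\la\om)=1$, so
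$$\int w\,d\nu=\vol(\Omega/G)<\infty,\qquad\int w'\,d\nu'=\vol(\Omega/G')<\infty.$$
Hence $\nu$ and $\nu'$ are $\sigma$-finite on $\mathcal B$. A non-null set on which both are finite is a coupling of $N$ and $N'$.

The derivative $\rho=d\nu/d\nu'$ is $G\times G'$-invariant. Consider the non-null sets among $\Omega_n=\{n\le\rho<n+1\}$. On $\Omega_n/N$ the group $\G$ has a fundamental domain of finite measure. The group $\La$ acts freely, and $\{e\in\sigma'\}$ meets each of its orbits in a non-empty finite set. So $\La$ also has a fundamental domain, of measure $\int_{\Omega_n}w'\,d\nu\le(n+1)\vol(\Omega/G')$.
\end{proof}

\section{Commuting subgroups}

We now locate subgroups with non-amenable centralizer. The last assertion below is essentially known \cite{Sa,CPS}. The point is that the first one holds for all $H$ and $\G$, with no exactness or approximation property.

\begin{thm}\label{commuting}
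Let $\Omega$ be a coupling of $G=H\wr_I\G$ with a countable group $G'$. Let $P,Q\le G'$ commute, with $P$ non-amenable. Then
$$X=X(Q,\G)\cup X(Q,H^{(I)}).$$
If $H$ is amenable, then $Q\prec^s\G$.
\end{thm}

\begin{proof}
Put $N=H^{(I)}$ and $X_0=X\setminus X(Q,\G)$. This set is invariant under $P$ and $Q$, and we may assume it is non-null. By Lemmas \ref{criterion}(1), \ref{ozawa} and \ref{amenable}(1), $P$ is $G/N$-amenable on $X_0$. If $H$ is amenable, this contradicts Lemma \ref{amenable}(2).

In general, suppose that the invariant set $X_1=X_0\setminus X(Q,N)$ is non-null. Fix a finite $P_0\subset P$ and $\e>0$. Choose $\eta:X_1\to\Prob(\G)$ such that
$$\int_{X_1}\|\eta(p\cdot x)-c(p,x)\eta(x)\|_1\,d\mu<\e\qquad(p\in P_0).$$
Let $\tilde\mu$ be the finite measure $\eta(x)(\g)\,d\mu(x)$ on $X_1\times\G$. Next, choose a finite $W\subset I$ so large that
$$\tilde\mu\{(x,\g):R(c(p,x))\not\subset\g W\}<\e\qquad(p\in P_0).$$
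Finally, Lemma \ref{criterion}(1) gives $q_n\in Q$ such that, for $g_n(x)=c(q_n,x)^{-1}$, the sequence $\bar g_n$ tends to infinity on $X_1$. For fixed $p$, the sequence $t_n(x)=c(p,q_n\cdot x)^{-1}$ is tight. Since $I$ has finite stabilizers, we can fix $n$ with
$$\tilde\mu\{(x,\g):g_n(x)L(t_n(x))\cap\g W\ne\emptyset\}<\e\qquad(p\in P_0).$$

Define $\Theta(x)=\sum_\g\eta(x)(\g)\,\delta_{\kappa_W(g_n(x),\g)}\in\Prob(G)$. By \eqref{comm} and Lemma \ref{window},
$$\kappa_W\big(g_n(p\cdot x),\overline{c(p,x)}\g\big)=c(p,x)\,\kappa_W(g_n(x),\g)$$
outside a set of $\tilde\mu$-measure less than $2\e$. Therefore $\int_{X_1}\|\Theta(p\cdot x)-c(p,x)\Theta(x)\|_1\,d\mu<5\e$ for $p\in P_0$. So $P$ is $G$-amenable on $X_1$, contradicting Lemma \ref{amenable}(2).
\end{proof}

\section{Rigid subgroups}

From now on, except in Section 6, $\Omega$ is a coupling of $G=H\wr_I\G$ and $G'=K\wr_J\La$. We put $N=H^{(I)}$, $N'=K^{(J)}$ and $\bar c(q,x)=\overline{c(q,x)}\in\G$.

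When $\La\prec^s\G$, let $\Sigma\subset\Omega$ be the fiber of $\varphi_\La$ over the trivial coset. It is $\G\times\La$-invariant and is a fundamental domain for $N$. We then choose $X$ to be a $\G$-fundamental domain in $\Sigma$. With this choice $c(q,x)\in\G$ if and only if $qx\in\Sigma$, and in particular $c(\La\times X)\subset\G$.

\begin{thm}\label{rigid}
If $H$ is amenable and $\La\in\Rig$, then $\La\prec^s\G$. Moreover, the sets $k\Sigma$, $k\in N'$, are pairwise disjoint, and $\Sigma$ is a coupling of $\G$ and $\La$.
\end{thm}

Since nothing is assumed about $\G$, the second part cannot be obtained by exchanging the two sides. We use the following lemma instead.

\begin{lem}\label{tight}
If $\La\prec^s\G$, then for each $k\in N'$ the family $(\bar c(\la k\la^{-1},\cdot))_{\la\in\La}$ is tight.
\end{lem}

\begin{proof}
It suffices to consider $k_n=\la_nk\la_n^{-1}$ with $\la_n\to\infty$. We have
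\begin{equation}\label{conj}
c(k_n,\la_n\cdot x)=c(\la_n,k\cdot x)\,c(k,x)\,c(\la_n,x)^{-1},
\end{equation}
and the outer factors lie in $\G$. By \eqref{supp}, $R(c(k_n,\la_n\cdot x))=c(\la_n,x)R(c(k,x))$. So \eqref{proper} gives
\begin{equation}\label{escape}
\mu\{x:R(c(k_n,x))\cap S\neq\emptyset\}\to0\qquad\text{for every finite }S\subset I.
\end{equation}

Fix $l\in N'$. For large $n$ it commutes with $k_n$. Put
$$u=c(l,x),\quad u'=c(l,k_n\cdot x),\quad g=c(k_n,x),\quad h=c(k_n,l\cdot x).$$
Then $u=h^{-1}u'g$. Using \eqref{supp} and $R(h^{-1})=hR(h)$, we get
$$R(u)\subset R(g)\cup g^{-1}R(u')\cup u^{-1}R(h).$$
Since $u$ does not depend on $n$, \eqref{escape} shows that the first and third sets miss $R(u)$ with probability tending to one. Hence, with probability tending to one,
\begin{equation}\label{return}
\bar c(k_n,x)\,R(c(l,x))\subset R(c(l,k_n\cdot x)).
\end{equation}

The set $\{x:c(l,x)\in\G\text{ for all }l\in N'\}$ is contained in $X(N',\G)$, which is null by Lemma \ref{malnormal}(2) and (4). So, given $\e>0$, there is a finite $E\subset N'$ such that $\bigcup_{l\in E}R(c(l,x))$ is non-empty with probability at least $1-\e$. Choose a finite $S\subset I$ containing this union with probability at least $1-\e$. By \eqref{return}, for large $n$ we have $\bar c(k_n,x)S\cap S\ne\emptyset$ with probability at least $1-4\e$. This confines $\bar c(k_n,x)$ to a finite set.
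\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\La_0$ be as in the definition of $\Rig$. We claim that $\La_0\prec^s\G$. If its centralizer is non-amenable, this is Theorem \ref{commuting}.

Otherwise $\La_0$ has relative property (T). This means that normalized positive definite functions on $\La$ which converge pointwise to $1$ converge uniformly on $\La_0$ \cite{Jo}. With $o$ as in Lemma \ref{affine}, the functions
$$\psi_t(\la)=\int_X\exp\big(-t\|c(\la,x)o-o\|^2\big)\,d\mu(x)$$
are positive definite and tend to $1$ pointwise as $t\to0$. If $X_0=X\setminus X(\La_0,\G)$ were non-null, Lemmas \ref{affine} and \ref{criterion}(2) would give $\inf_{\La_0}\psi_t\le1-\mu(X_0)$ for every $t>0$. This proves the claim.

By Lemma \ref{malnormal}(3), the stabilizer of $\varphi_{\La_0}$ in $\La$ is almost malnormal and contains $\La_0$. So it equals $\La$, and $\La\prec^s\G$.

Suppose that $\Sigma\cap k^{-1}\Sigma$ is non-null for some $e\ne k\in N'$. Then $\delta=\mu\{x:c(k,x)\in\G\}$ is positive. Let $k_n=\la_nk\la_n^{-1}$ with $\la_n\to\infty$. By \eqref{conj}, $c(k_n,\cdot)=\bar c(k_n,\cdot)$ on a set of measure $\delta$. But $k_n\to\infty$, so the left side tends to infinity by \eqref{proper}, while the right side is tight by Lemma \ref{tight}. This contradiction shows that the sets $k\Sigma$ are disjoint. Hence $\vol(\Sigma/\La)\le\vol(\Omega/G')<\infty$. Also $\vol(\Sigma/\G)=m(X)$ is finite and positive, so $\Sigma$ is a coupling.
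\end{proof}

\section{ME-rigidity results}

\begin{proof}[Proof of Theorem \ref{A}]
Assume first that $K$ is non-amenable. For $j\in J$, the group $Q_j=K^{(J\setminus\{j\})}$ is infinite and normal in $N'$. By Lemma \ref{malnormal}, $X(Q_j,\G)=X(N',\G)=X(G',\G)$ is null. Since $Q_j$ commutes with the non-amenable group $K_j$, Theorem \ref{commuting} gives $Q_j\prec^sN$.

Take $j\ne j'$, so that $N'=Q_jQ_{j'}$. By Lemma \ref{criterion}(3), the family
$$\bar c(qq',x)=\bar c(q,q'\cdot x)\,\bar c(q',x)\qquad(q\in Q_j,\ q'\in Q_{j'})$$
is tight, and so $N'\prec^sN$. By Lemma \ref{amenable}(2), $N$ is non-amenable, and hence so is $H$. We may therefore exchange the two sides and obtain $N\prec^sN'$. Lemma \ref{quotient} now gives $\G\ME\La$ and $N\ME N'$.

By symmetry, this also shows that $H$ is amenable if and only if $K$ is. It remains to treat the case where both are amenable and $\La\in\Rig$. Then $\G\ME\La$ by Theorem \ref{rigid}, and the infinite amenable groups $N,N'$ are measure equivalent by \cite{OW}.
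\end{proof}

Ding and Drimbe \cite[Theorem E]{DD} proved that if two countably infinite direct sums of non-amenable bi-exact groups are measure equivalent, then so are their summands, up to a permutation. Together with Theorem \ref{A} this gives:

\begin{cor}\label{biexact}
Let $H,K$ be non-amenable and bi-exact. If $H\wr_I\G\ME K\wr_J\La$, then $\G\ME\La$ and $H\ME K$.
\end{cor}

Tucker-Drob and Wr\'obel \cite{TW} proved that $\G\ME\La$ implies $B^{(\mathbb N)}\wr\G\ME B^{(\mathbb N)}\wr\La$ for every countable group $B$. Theorem \ref{A} supplies a converse.

\begin{cor}
Let $B$ be non-amenable and let $\G,\La$ be infinite. Then $B^{(\mathbb N)}\wr\G\ME B^{(\mathbb N)}\wr\La$ if and only if $\G\ME\La$.
\end{cor}

In particular, the conclusion $\G\ME\La$ of Theorem \ref{A} cannot be strengthened in general. One case is not covered by the theorem, namely amenable lamps with neither acting group in $\Rig$. Part of it is handled by \cite{MS}, and we do not know whether $\G\ME\La$ always holds there.

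\section{Self-couplings of a right-angled Artin group}

From now on $\G$ is the group of Theorem \ref{B}. Put
$$Z_i=\langle a_i\rangle,\quad\Delta_1=\langle a_0,a_2\rangle,\quad\Delta_2=\langle a_1,a_3\rangle,\quad V_i=Z_i\times\Delta_i\quad(i=1,2),$$
and $A=Z_1\times Z_2$. The groups $\Delta_i$ are free of rank two, and $\G=V_1*_AV_2$. Let $T$ be the Bass--Serre tree, with adjacent vertices $v_1,v_2$ fixed by $V_1,V_2$. For $v=\g v_i$, put $Z_v=\g Z_i\g^{-1}$.

Since $Z_{3-i}$ is malnormal in $\Delta_i$, the stabilizers of two distinct edges at a vertex $u$ intersect in $Z_u$. Also $Z_1\cap Z_2=\{e\}$. It follows that:
\begin{enumerate}
\item[(T1)] if $u$ lies strictly between $v$ and $w$, then the stabilizer of $(v,w)$ is contained in $Z_u$;
\item[(T2)] $Z_v\cap Z_w=\{e\}$ for $v\ne w$;
\item[(T3)] $\G$ acts freely on the ordered pairs of vertices at distance $3$.
\end{enumerate}
We call the elements of $\mathcal L=\G/Z_1\sqcup\G/Z_2$ \emph{lines}. The line $\g Z_i$ \emph{lies over} the vertex $v=\g v_i$, and its stabilizer is $Z_v$. Let $\La$ be a second copy of $\G$, whose associated objects are written with primes.

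\begin{thm}\label{self}
Let $\Sigma$ be a coupling of $\G$ and $\La$.
\begin{enumerate}
\item For each vertex $v'$ of $T'$ there is a $\G$-equivariant, $Z_{v'}$-invariant map $\theta_{v'}:\Sigma\to\mathcal L$. If $\Phi_\om(v')$ is the vertex under $\theta_{v'}(\om)$, then $\Phi_\om:T'\to T$ is an isomorphism of trees, and $\Phi_{\g\la\om}=\g\Phi_\om\la^{-1}$.
\item $\vol(\Sigma/\G)=\vol(\Sigma/\La)$.
\end{enumerate}
\end{thm}

Maps like $\Phi$ are a familiar tool from the work of Kida \cite{Ki} and Horbez and Huang \cite{HH}. Statement (2) is known for right-angled Artin groups with finite outer automorphism group \cite[Proposition 5.9]{EH}, and for our $\G$ under irreducibility assumptions on the actions \cite{HHI}. Its topological analogue is the invariance of covering degrees for graph manifolds \cite{WW}. We need it for all couplings of $\G$, so we give a proof.

\begin{proof}
\emph{Step 1: construction of $\theta_{v'}$.} Let $Q=Z_{v'}$, and let $P\le\La$ be a non-abelian free group commuting with $Q$. The group $\G$ is an HNN extension of $A$, with stable letters $a_0$ and $a_3$ centralizing $Z_1$ and $Z_2$. The corresponding tree $T_0$ has vertex set $\G/A$ and edge set $\mathcal L$. Its vertex set embeds equivariantly in an affine Hilbert space, with $\|v-w\|^2=d(v,w)$.

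Suppose that $X_0=X\setminus(X(Q,Z_1)\cup X(Q,Z_2))$ is non-null, and apply Lemma \ref{criterion}(2) to a vertex $o$ of $T_0$. In the second alternative, let $\zeta(g)$ be the uniform measure on the vertices of $[o,go]$. Then $\|\zeta(sgt)-s\zeta(g)\|_1\to0$ as $d(o,go)\to\infty$. Lemma \ref{amenable} shows that $P$ is amenable, which is false.

In the first alternative, take the centers of the bounded sets. On $X_0$ they cannot be midpoints of edges, so the $P$-invariant set $X_1=X_0\cap X(Q,A)$ is non-null. A $Q$-equivariant map $X_1\to\Fin(\G/A)$ has singleton values, since otherwise the edges of the convex hull would give a map to $\Fin(\mathcal L)$. Hence this map is unique, and therefore $P$-equivariant. Again $P$ is amenable, by Lemma \ref{amenable}(2).

So there is a $Q$-equivariant map $X\to\Fin(\mathcal L)$. By (T2), a finite set containing lines over two different vertices has finite stabilizer. By Lemma \ref{criterion}(4), all lines given at a point by such maps, even by maps defined only on invariant subsets, lie over a single vertex $\Phi_\om(v')$. This uniqueness gives $\Phi_{\g\la\om}=\g\Phi_\om\la^{-1}$. Since $\Delta_i$ is torsion-free, the stabilizer of a finite set of lines over $v$ is $Z_v$, which fixes each of them. So we can select one line equivariantly, and this defines $\theta_{v'}$.

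\emph{Step 2: $\Phi_\om$ is an isomorphism.} By symmetry we also have maps $\theta'_v:\Sigma\to\mathcal L'$ and $\Phi'_\om:T\to T'$. Let $\ell$ be a line over $v$ and $\ell'$ a line over $w'$. Suppose that $E=\{\theta_{v'}=\ell\}$ and $E'=\{\theta'_v=\ell'\}$ have non-null intersection. Both sets are $Z_v$-invariant. Moreover $Z_{v'}$ acts on $E/Z_v$, which has finite measure by \eqref{induce}. By Poincar\'e recurrence, some $e\ne z\in Z_{v'}$ satisfies $m(zE'\cap E')>0$. Then $z$ fixes $\ell'$, so $w'=v'$ by (T2). Thus $\Phi'_\om\Phi_\om$ is the identity, and likewise so is $\Phi_\om\Phi'_\om$.

Let $v',w'$ be adjacent. Then $Z_{v'}$ fixes both, so the pair $(\Phi_\om(v'),\Phi_\om(w'))$ is a $Z_{v'}$-invariant function of $\om$. Where these two vertices are not adjacent, (T1) lets us choose, equivariantly, a line over a vertex strictly between them. This contradicts the uniqueness in Step 1. So $\Phi_\om$ preserves adjacency, and so does $\Phi'_\om$.

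\emph{Step 3: covolumes.} Each $\Phi_\om$ either preserves or exchanges the two types of vertices, and this splits $\Sigma$ into two invariant parts. The automorphism $a_i\mapsto a_{3-i}$ exchanges the types, so it suffices to treat the case where they are preserved. Put $\Sigma_i=\{\om:\Phi_\om(v_i')=v_i\}$ and $\Sigma_{12}=\Sigma_1\cap\Sigma_2$. By \eqref{induce},
$$\vol(\Sigma_i/V_i)=\vol(\Sigma/\G),\qquad\vol(\Sigma_i/V_i')=\vol(\Sigma/\La).$$
So $\Sigma_i$ is a coupling of $V_i$ and $V_i'$. In it we have $Z_i'\prec^sZ_i$ and $Z_i\prec^sZ_i'$, by means of $\theta_{v_i'}$ and $\theta'_{v_i}$.

By Lemma \ref{quotient}, $\Sigma_1/Z_1$ is a countable disjoint union of couplings of $\Delta_1$ and $\Delta_1'$. By Gaboriau's proportionality theorem for $\ell^2$-Betti numbers \cite{Ga}, the two covolumes of a self-coupling of $\mathbb F_2$ are equal. Hence
$$\vol(\Sigma/\G)=\vol\big(\Sigma_1/(Z_1\times\Delta_1)\big)=\vol\big(\Sigma_1/(Z_1\times\Delta_1')\big).$$
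Partition $\Sigma_1$ according to the neighbor $\Phi_\om^{-1}(v_2)$ of $v_1'$. The group $Z_1$ preserves each part. The group $\Delta_1'$ permutes the parts transitively, and the stabilizer of $\Sigma_{12}$ in it is $Z_2'$. By \eqref{induce},
$$\vol(\Sigma/\G)=\vol\big(\Sigma_{12}/(Z_1\times Z_2')\big).$$
The same argument for $\Sigma_2/Z_2'$, with $\Delta_2$ permuting the neighbors of $v_2$, gives
\[\vol(\Sigma/\La)=\vol\big(\Sigma_2/(\Delta_2\times Z_2')\big)=\vol\big(\Sigma_{12}/(Z_1\times Z_2')\big).\qedhere\]
\end{proof}

\section{Rigidity of the order of the lamps}

We keep $\G$ and $\La$ as in Section 6, and record two more properties of $\G$.

First, $\G\in\Rig$. Indeed, $Z_1$ commutes with $\Delta_1$, and an almost malnormal subgroup containing $a_1$ must contain $a_0$ and $a_2$, and then $a_3$.

Second, the homomorphism $\chi:\G\to\mathbb Z$ with $\chi(a_i)=1$ has free kernel $\G_0$ of rank three. To see this, let $\G_0$ act on the tree of $\langle a_0,a_1\rangle*_{Z_1}A*_{Z_2}\langle a_2,a_3\rangle$. Since $\chi$ maps each edge group isomorphically onto $\mathbb Z$, the quotient is a segment with three vertices. The edge stabilizers are trivial and the vertex stabilizers are infinite cyclic.

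Theorem \ref{B} will follow from the next inequality.

\begin{thm}\label{inequality}
Let $H,K$ be non-trivial finite groups, and let $M$ be a non-empty countable set with trivial action. If $H\wr\G\ME K\wr_{\La\times M}\La$, then $|M|\log|K|\le\log|H|$.
\end{thm}

A \emph{rank function}, or polymatroid, on a countable set $\mathcal E$ is a non-decreasing real function $r$ on its finite subsets with $r(\emptyset)=0$ and
$$r(Y\cup Z)+r(Y\cap Z)\le r(Y)+r(Z).$$
The quantity $r(Y|Z)=r(Y\cup Z)-r(Z)$ is subadditive in $Y$ and non-increasing in $Z$. For infinite $Z$ we define it as the infimum over the finite subsets of $Z$. For every $C\subset\mathcal E$, the function $r'=r(\cdot|C)$ is again a rank function, and $r'(Y|Z)=r(Y|Z\cup C)$.

The functional in the next proof, and its monotonicity under splittings, are those of Bowen \cite{Bo}. Polymatroids are also used in connection with the $f$-invariant in \cite{ST}.

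\begin{lem}\label{free}
Let a free group $\G_0$ of finite rank act on $\mathcal E$, preserving a rank function $r$. Let $Y,Z\subset\mathcal E$ be finite. Assume that $r(UZ)=|U|r(Z)$ for all finite $U\subset\G_0$, and that $r(Y|\G_0Z)=0$. Then $r(Z)\le r(Y)+r(Z|\G_0Y)$.
\end{lem}

\begin{proof}
Let $S$ be a free basis. The quantity $\iota(E,E')=r(E)+r(E')-r(E\cup E')$ is non-negative, symmetric, and non-decreasing in each variable. Put
$$F(E)=r(E)-\sum_{s\in S}\iota(E,sE),$$
and note that $\iota(E,sE)=\iota(E,s^{-1}E)$. If $E\subset E'$ and $\delta=r(E')-r(E)$, then $0\le\iota(E',sE')-\iota(E,sE)\le2\delta$. So
\begin{equation}\label{cont}
F(E)-2|S|\delta\le F(E')\le F(E)+\delta.
\end{equation}
If moreover $E'\subset E\cup tE$ for some $t\in S^{\pm1}$, then $\iota(E',tE')\ge\iota(E',tE)=\iota(E,tE)+\delta$, and so $F(E')\le F(E)$.

Let $U_n$ be the ball of radius $n$ in $\G_0$. One passes from $U_nY$ to $U_{n+1}Y$ by adding the sets $tU_nY$ one at a time. Hence $F(U_nY)$ is non-increasing in $n$, and $F(U_nY\cup U_kZ)$ is non-increasing in $k$. Since $U_k$ spans a subtree of the Cayley graph,
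$$F(U_kZ)=r(Z)\Big(|U_k|-\sum_{s\in S}|U_k\cap sU_k|\Big)=r(Z).$$
For fixed $n$ we have $r(U_nY|U_kZ)\to0$ as $k\to\infty$. Using \eqref{cont} twice,
\begin{align*}
r(Z)&=\lim_kF(U_nY\cup U_kZ)\le F(U_nY\cup Z)\\
&\le F(U_nY)+r(Z|U_nY)\le r(Y)+r(Z|U_nY).
\end{align*}
Now let $n\to\infty$.
\end{proof}

\begin{lem}\label{rank}
Let $r$ be a $\G$-invariant rank function on $\mathcal E=\G\times(M\sqcup\{*\})$, and let $\alpha=r(\{(e,*)\})$. Assume that:
\begin{enumerate}
\item there is $\beta$ with $r(Z)=\beta|Z|$ for all finite $Z\subset\G\times M$;
\item $r(Y|\G\times M)=r(Y|\G\times\{*\})=0$ for all finite $Y\subset\mathcal E$.
\end{enumerate}
Then $|M_0|\beta\le\alpha$ for every finite $M_0\subset M$.
\end{lem}

\begin{proof}
Given $\e>0$, choose $k$ with $r(\{e\}\times M_0\,|\,\chi^{-1}([-k,k])\times\{*\})<\e$. For $n\ge1$ put
$$Z=\{a_0^j:0\le j<n\}\times M_0,\qquad Y=\{a_0^j:-k\le j<n+k\}\times\{*\}.$$
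Let $r'=r(\cdot|C)$, where $C=(\G\times M)\setminus\G_0Z$. This rank function is $\G_0$-invariant. By (1), $r'(UZ)=|U|\,n|M_0|\beta$ for finite $U\subset\G_0$. By (2), $r'(Y|\G_0Z)=0$. By subadditivity and invariance, $r'(Y)\le(n+2k)\alpha$ and $r'(Z|\G_0Y)\le n\e$. So Lemma \ref{free} gives
$$n|M_0|\beta\le(n+2k)\alpha+n\e.$$
Divide by $n$, let $n\to\infty$, and then let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inequality}]
Let $\Omega$ be a coupling. We use the notation of Section 4, with $I=\G$ and $J=\La\times M$.

\emph{Step 1: two coordinate systems.} Theorem \ref{rigid} applies in both directions. It gives $\G\times\La$-invariant fundamental domains $\Sigma$ for $N$ and $\Sigma'$ for $N'$, and the $N$-translates of $\Sigma'$ are disjoint. The map $f\om\mapsto f\G$, for $f\in N$ and $\om\in\Sigma'$, is $G$-equivariant and $\La$-invariant. So it agrees with $\varphi_\La$ by Lemma \ref{malnormal}(1), and $\Sigma'\subset\Sigma$. By symmetry, $\Sigma=\Sigma'$.

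For $\om\in\Sigma$, $f\in N$ and $k\in N'$, let $f\star\om$ be the point of $\Sigma\cap N'f\om$, and let $k\star\om$ be the point of $\Sigma\cap Nk\om$. This defines free measure preserving actions of $N$ and $N'$ on $\Sigma$. They have the same orbits, namely the sets $\Sigma\cap(N\times N')\om$. Call the resulting equivalence relation $\mathcal N$. For $\g\in\G$ and $\la\in\La$,
\begin{equation}\label{equiv}
\g\la(f\star\om)=(\g f\g^{-1})\star\g\la\om,\qquad\g\la(k\star\om)=(\la k\la^{-1})\star\g\la\om.
\end{equation}

\emph{Step 2: the map $\Phi$ of Theorem \ref{self} is $\mathcal N$-invariant.} For $x\in X$ we have $k\star x=\bar c(k,x)^{-1}(k\cdot x)$. So it suffices to show that $\Phi_{k\cdot x}(v')=\bar c(k,x)\Phi_x(v')$ for every $k\in N'$ and every vertex $v'$.

Write $\theta_{v'}(x)=s(x)Z_{i(x)}$ with $s(x)\in\G$, and take $z_n\to\infty$ in $Z_{v'}$. The elements
$$y_n(x)=s(z_n\cdot x)^{-1}c(z_n,x)s(x)$$
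lie in $Z_{i(x)}$ and tend to infinity, by \eqref{proper}. Put $g(x)=s(k\cdot x)^{-1}\bar c(k,x)s(x)$. By \eqref{conj},
$$y_n(k\cdot x)\,g(x)\,y_n(x)^{-1}=s(z_nk\cdot x)^{-1}\,\bar c(z_nkz_n^{-1},z_n\cdot x)\,s(z_n\cdot x),$$
and this sequence is tight by Lemma \ref{tight}.

If $g(x)v_{i(x)}\ne v_{i(k\cdot x)}$, then by (T2) the map $(y,y')\mapsto yg(x)y'^{-1}$ is injective on $Z_{i(k\cdot x)}\times Z_{i(x)}$. So on the set of such $x$ the left side above tends to infinity, and this set must be null. This is the desired identity.

Fix two vertices of $T'$ at distance $3$. Let $D$ be the set of $\om$ such that $\Phi_\om$ maps this pair into a fixed set of representatives for the $\G$-orbits of pairs. By (T3), $D$ is an $\mathcal N$-invariant fundamental domain for $\G$ in $\Sigma$. Using $\Phi_\om^{-1}$, we get in the same way an $\mathcal N$-invariant fundamental domain $D'$ for $\La$. By Theorem \ref{self}(2), we may normalize $m$ so that $m(D)=m(D')=1$.

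\emph{Step 3: a rank function.} For a finite set $E\subset I\sqcup J$, define
\begin{align*}
[\om]_E&=\big(H^{(E\cap I)}\star\om\big)\cap\big(K^{(E\cap J)}\star\om\big),\\
r_\om(E)&=|E\cap I|\log|H|+|E\cap J|\log|K|-\log|[\om]_E|.
\end{align*}
The sets $[\om]_E$ are the classes of a finite subrelation of $\mathcal N$.

For $\g\in\G$ let $\La_\om(\g)=\{\la\in\La:\g^{-1}\la^{-1}\om\in D\}$. These sets partition $\La$ and depend only on the $\mathcal N$-class of $\om$. They are almost surely finite, because
\begin{equation}\label{mass}
\int_{D'}|\La_\om(\g)|\,dm=\sum_{\la\in\La}m(D'\cap\la\g D)=m(D)=1.
\end{equation}
For a finite set $Y\subset\mathcal E=\G\times(M\sqcup\{*\})$, put
$$Y_\om=\{\g:(\g,*)\in Y\}\ \sqcup\bigcup_{(\g,j)\in Y,\ j\in M}\La_\om(\g)\times\{j\}\ \subset I\sqcup J,$$
and
$$r(Y)=\int_{D'}r_\om(Y_\om)\,dm(\om).$$
The integrand is non-negative, and it is integrable by \eqref{mass}. We have $\La_{\g_0\la_0\om}(\g_0\g)=\la_0\La_\om(\g)$. Together with \eqref{equiv}, this shows that the integrand is unchanged when $(\om,Y)$ is replaced by $(\g_0\la_0\om,\g_0Y)$. In particular $D'$ can be replaced by any other $\La$-fundamental domain, such as $\g_0D'$. Hence $r$ is $\G$-invariant.

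We check that $r$ is a rank function. Clearly $r(\emptyset)=0$. Fix a finite $U\subset\mathcal E$. Since $D'$ and $U_\om$ are $\mathcal N$-invariant, the sets $[\om]_{U_\om}$ are the classes of a finite measure preserving equivalence relation on $D'$. So the integrand may be replaced by its average over these classes.

Let $W=[\om_0]_{U_{\om_0}}$ be one class, with the uniform probability measure. Each $\om\in W$ is uniquely of the form $f\star\om_0=k\star\om_0$. This defines random variables $\xi_p$ on $W$ for $p\in U_{\om_0}$, namely $\xi_p=f(p)\in H$ if $p\in I$, and $\xi_p=k(p)\in K$ if $p\in J$. For $E\subset U_{\om_0}$, the classes $[\om]_E$ in $W$ are exactly the fibers of $(\xi_p)_{p\in U_{\om_0}\setminus E}$. Hence the average of $r_\om(E)$ over $W$ is
$$|E\cap I|\log|H|+|E\cap J|\log|K|-\log|W|+\Ent\big((\xi_p)_{p\in U_{\om_0}\setminus E}\big),$$
where $\Ent$ denotes Shannon entropy.

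This expression is submodular in $E$, because joint entropy is submodular and complementation exchanges unions and intersections. It is non-decreasing, because deleting a variable $\xi_p$ lowers the entropy by at most $\log|H|$ if $p\in I$, and by at most $\log|K|$ if $p\in J$. The map $Y\mapsto Y_{\om_0}$ preserves unions and intersections. So $r$ is non-decreasing and submodular on the subsets of $U$, and $U$ was arbitrary.

\emph{Step 4: conclusion.} If $E\subset I$ or $E\subset J$, then $[\om]_E=\{\om\}$. With \eqref{mass}, this gives
$$r(\{(e,*)\})=\log|H|,\qquad r(Z)=|Z|\log|K|\quad(Z\subset\G\times M\text{ finite}).$$
Let $Y\subset\G\times\{*\}$ be finite, and let $Z$ increase to $\G\times M$. Then $Z_\om$ increases to $J$. Since the two actions have the same orbits, $[\om]_{Y_\om\cup Z_\om}$ is eventually all of $H^{(Y_\om)}\star\om$. By dominated convergence,
$$r(Y|Z)=\int_{D'}\big(|Y|\log|H|-\log|[\om]_{Y_\om\cup Z_\om}|\big)\,dm\longrightarrow0.$$
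In the same way, if $Z\subset\G\times M$ is finite and $Y$ increases to $\G\times\{*\}$, then
$$r(Z|Y)=\int_{D'}\big(|Z_\om|\log|K|-\log|[\om]_{Y_\om\cup Z_\om}|\big)\,dm\longrightarrow0.$$
So Lemma \ref{rank} applies with $\alpha=\log|H|$ and $\beta=\log|K|$, and gives $|M|\log|K|\le\log|H|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Two amenable groups of the same cardinality have orbit equivalent free ergodic actions \cite{OW}. Taking the $\G$-th power of an orbit equivalence gives an orbit equivalence between free actions of their wreath products with $\G$ (\cite[Section 7]{DKLT}, \cite[Section 2]{TW}). In particular, $|H|=|K|$ implies $H\wr\G\ME K\wr\G$.

Conversely, assume $H\wr\G\ME K\wr\G$. By Theorem \ref{A}, $K$ is amenable. If $K$ were infinite, the first paragraph would give
$$H\wr\G\ME C_2^{(\mathbb N)}\wr\G=C_2\wr_{\G\times\mathbb N}\G,$$
contradicting Theorem \ref{inequality}. So $K$ is finite. Theorem \ref{inequality} with $|M|=1$, applied in both directions, gives $|H|=|K|$.
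\end{proof}

\begin{rem}
The free normal subgroup $\G_0$ is essential to our proof of Lemma \ref{rank}. We do not know whether Theorem \ref{B} holds for $SL_3(\mathbb Z)$, or for any other infinite group with property (T).
\end{rem}

\end{document}
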